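\documentclass[a4paper,11pt,fleqn]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{oss}[defin]{Remark}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{teo}[defin]{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\begin{center}
{\large \textbf{CLOSED ORIENTED 4-MANIFOLDS ARE STABLY\\ DEHN FILLINGS OF HYPERBOLIC 4-MANIFOLDS}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.3in}

\noindent ABSTRACT: We prove that every closed oriented smooth $4$-manifold, after connected sum with suitably many copies of $\CP$ and $\CPb$, contains a link of tori whose complement is hyperbolic of finite volume. The complement is tessellated by regular ideal $24$-cells. The main step realizes every finitely presented group, together with every class in its fourth homology, by a Dehn filling of a hyperbolic $4$-manifold.

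\section{Introduction}
By a theorem of Myers \cite{My}, every closed orientable $3$-manifold is a Dehn filling of a cusped hyperbolic one. Dehn filling makes sense in dimension four as well. Let $M$ be an oriented, complete, finite-volume hyperbolic $4$-manifold whose cusps are {\em toric}, that is, have section $T^3$. Choose a {\em slope}, a primitive element of $\pi_1(T^3)$, on each cusp. Truncate the cusps and attach copies of $T^2\times D^2$ so that the slopes bound discs. The closed manifold $\overline M$ contains a link of tori with complement $M$, and every link of tori with such a complement arises in this way.

There are two well-known restrictions on $\overline M$. Its Euler characteristic is positive, being the volume of $M$ divided by $4\pi^2/3$. Its signature is zero, by the formula of Long and Reid \cite{LR}. Ivan\v{s}i\'c \cite{Iv} obtained the $4$-sphere as a filling, see also \cite{IRT}, and Saratchandran \cite{Sa} obtained the connected sums of an even number of copies of $S^2\times S^2$. These examples come from the $24$-cell manifolds of Ratcliffe and Tschantz \cite{RT}. In section \ref{stab} we prove a stable four-dimensional analogue of the theorem of Myers:

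\begin{teo}\label{main}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold. For infinitely many pairs $(a,b)$, the manifold $X\#a\CP\#b\CPb$ is diffeomorphic to a Dehn filling of a hyperbolic $4$-manifold. If $X$ has signature zero and its universal cover is not spin, the same holds for $X\#k(S^2\times S^2)$, for infinitely many $k$.
\end{teo}

Necessarily $b-a$ is the signature of $X$. Thus the signature is the only obstruction that survives connected sums with $\CP\#\CPb$. Theorem \ref{main} rests on the following result, which is proved in section \ref{group}:

\begin{teo}\label{realize}
Let $G$ be a finitely presented group and let $z\in H_4(G;\Z)$. There is a connected oriented hyperbolic $4$-manifold $M$, with toric cusps and tessellated by regular ideal $24$-cells, which has a Dehn filling $\overline M$ with the following properties. There is an isomorphism $\pi_1(\overline M)\cong G$ under which the fundamental class maps to $z$, and the universal cover of $\overline M$ is not spin.
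\end{teo}

We are not aware of earlier results that apply to arbitrary closed oriented $4$-manifolds. The closest one we know is due to Gaifullin \cite{Ga}, who realizes a {\em multiple} of every four-dimensional homology class by a closed hyperbolic manifold. We need the class itself, and we need to control the fundamental group. Our basic piece is the block of Kolpakov and Martelli \cite{KM}. As in \cite{KM} and in the work of Slavich \cite{Sl}, we steer the cusps by choosing how to glue geodesic boundary components. Flat cubulations serve as models for hyperbolic manifolds also in \cite{BRR}, following \cite{CD}. Our diagrams of curves on surfaces are modelled on the shadows used in \cite{CT}.

We do not bound $a$, $b$ or the number of cusps. We also leave open whether connected sums with $S^2\times S^2$ alone suffice when $X$ has signature zero and spin universal cover.

\section{The 24-cell and the block}\label{cell}

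Let $O$ be the cross-polytope with vertices $\pm e_1,\dots,\pm e_4$. Its $16$ facets are tetrahedra, indexed by four signs. We colour a facet red or blue according to whether the number of minus signs is even or odd. The midpoints of the $24$ edges of $O$ are the vertices of a $24$-cell. Let $\mathcal C$ be its regular ideal hyperbolic realization, which is right-angled.

The polytope $\mathcal C$ has a red or blue facet for each facet of $O$, and a green facet for each vertex of $O$. Facets of the same colour are never adjacent. The link of the ideal vertex corresponding to an edge $uw$ is the product of a square and an interval. Its two ends lie in the green facets $u$ and $w$, and the sides of the square are alternately red and blue.

Consider a space with some unglued red and blue facets. Its {\em double mirroring} consists of four copies of it, called {\em sheets} and indexed by $(\Z/2)^2$. Two sheets are glued by the identity along the red facets if they differ only in the first coordinate, and along the blue facets if they differ only in the second.

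The {\em block} $\mathcal B$ is the double mirroring of $\mathcal C$. It is an orientable hyperbolic manifold with eight totally geodesic boundary components. We call these {\em ports} and name them after the vertices of $O$. Each port is the double mirroring of a checkerboard-coloured ideal octahedron. For each edge $uw$ of $O$, the block has a cusp with section $T^2\times I$ joining the ports $u$ and $w$, which we call a {\em strand}. The six cusps of the port $u$ are thus named after the six vertices adjacent to $u$.

All blocks will be oriented. A colour-preserving isometry between the octahedra of two ports lifts to the ports. The lift can be made orientation-reversing by composing it with a reflection that permutes the sheets, and we always glue ports by such lifts. The colour-preserving symmetries of the octahedron are transitive on pairs of adjacent vertices and on pairs of opposite vertices. They also realize every bijection between the vertices of two faces of the same colour.

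After gluing, strands are concatenated into chains. A closed chain is a cusp whose section is a mapping torus of $T^2$. The monodromy preserves the orientation and the two coloured directions, so its linear part is $\pm1$. The cusp is toric when the sign is $+$. A slope contained in the fibre is a {\em meridian}, and a slope meeting the fibre once is a {\em longitude}.

\begin{lem}\label{twist}
Given two opposite cusps of a port, some orientation-preserving and colour-preserving isometry of the port fixes both, with linear part $+1$ on one and $-1$ on the other.
\end{lem}
\begin{proof}
Take the cusps $\pm e_2$ of the port $e_1$. The symmetry exchanging $e_3$ and $e_4$ swaps the two blue faces at $e_2$ and preserves the red ones. At $-e_2$ it swaps the two red faces and preserves the blue ones. Compose its lift with the reflection in the blue faces.
\end{proof}

Let $W$ be the group generated by the reflections in the red and blue facets of $\mathcal C$. Then $\pi_1(\mathcal B)$ is the kernel of the colouring map $W\to(\Z/2)^2$. A strand has a red meridian $rr'$ and a blue meridian $bb'$, where $r,r',b,b'$ are the reflections at the corresponding ideal vertex.

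Suppose that $\mathcal B$ lies in a space $Z$. A subspace of $Z$ is {\em null} if its loops are null-homotopic in $Z$. Two red facets, or two blue facets, are {\em tied} if the product of their reflections is trivial in $\pi_1(Z)$. This is an equivalence relation. Two facets of the same colour that meet a common port share a cusp of that port, so they are tied exactly when the corresponding meridian is null-homotopic. In particular ties pass across glued ports.

\begin{lem}\label{null}
If all red facets are tied and all blue facets are tied, then $\mathcal B$ is null. The facets of one colour are all tied as soon as this holds separately at each of three ports $x,-x,y$.
\end{lem}
\begin{proof}
The reflections $r$ and $b$ at an ideal vertex generate $W$ modulo $\pi_1(\mathcal B)$, and they fix or invert the meridians there. Hence the normal closure in $\pi_1(\mathcal B)$ of all red and blue meridians is normal in $W$. In the quotient of $W$ all red reflections coincide and so do all blue ones. The quotient is therefore $(\Z/2)^2$, which proves the first claim. For the second, every red or blue facet meets $x$ or $-x$, and $y$ meets facets of both kinds in each colour.
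\end{proof}

\section{A hyperbolic manifold for every homology class}\label{class}

\begin{defin}
Let $K$ be obtained from finitely many copies of $O$, called {\em tiles}, by pairing all their facets isometrically, red with red and blue with blue. We call $K$ {\em admissible} if:
\begin{enumerate}
\item it is connected and oriented;
\item the cycle of tiles around each triangle has length four, with the identity as return map;
\item no edge is identified with itself in reverse;
\item its vertices are divided into two types $A$ and $B$, with two of each type in every tetrahedron.
\end{enumerate}
\end{defin}

Replace each tile of an admissible $K$ by $\mathcal C$. We get an oriented hyperbolic manifold $N$, whose geodesic boundary $Y$ has one component for each vertex of $K$. Each edge $e$ of $K$ gives a cusp with section $T_e\times I$. Here $T_e$ is an orientable flat surface, hence a torus, with one square for each occurrence of $e$ in a tile. After truncating the cusps, there is a degree one map $N\to K$ that collapses the components of $Y$ to the vertices and $T_e\times I$ to $e$.

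\begin{prop}\label{cycle}
For every group $G$ and every $z\in H_4(G;\Z)$, there are an admissible complex $K$ and a map $f:K\to BG$ with $f_*[K]=z$.
\end{prop}

The proof occupies the rest of this section. Call a point of $\Z^4$ even or odd according to the sum of its coordinates. The eight odd vertices of a unit cube span a regular cross-polytope, which will be a tile. The eight neighbours of an even point span another one, which we call a {\em hole}. Tiles and holes tessellate $\R^4$, with two tiles and one hole around each triangle. We colour a facet of a tile red if it faces a hole, and blue otherwise.

The {\em index} of an odd point is the unique $i$ such that its $i$-th coordinate differs in parity from the other three. In each tile and each hole, opposite vertices have the same index and all four indices occur. Indices $1,2$ form type $A$, and indices $3,4$ form type $B$. Consider the commuting involutions
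\[ h_1(x)=(1-x_1,1-x_2,x_3,x_4),\qquad h_2(x)=(x_2,x_1,x_4,x_3). \]
They fix $o=(\frac12,\frac12,\frac12,\frac12)$ and preserve the orientation and the tessellation. Both permute the indices as $(12)(34)$, so they preserve types.

\begin{lem}\label{flat}
There are a closed connected oriented $4$-manifold $X$, a torsion-free group $\Gamma$ with homomorphisms $\Gamma\to G$ and $\rho:\Gamma\to\langle h_1,h_2\rangle$, and a principal $\Gamma$-covering $\widetilde X\to X$, such that:
\begin{enumerate}
\item the composition $X\to B\Gamma\to BG$ sends $[X]$ to $z$;
\item the preimage in $\widetilde X$ of the complement of a point $x_0\in X$ admits a $\rho$-equivariant local diffeomorphism to $\R^4$.
\end{enumerate}
\end{lem}
\begin{proof}
Every finite connected complex receives a homology isomorphism from a finite aspherical complex \cite{Ma}. Hence $z$ comes from a torsion-free group $G_0$. By Thom \cite{Th}, it is represented by a map $X_0\to BG_0$ from a closed connected oriented manifold.

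The class $w_2(X_0)$ has an integral lift, so it is dual to an embedded connected oriented surface $F$. Taking connected sums with projective lines in copies of $\CP$ or $\CPb$, we may suppose that $F$ has a neighbourhood $F\times D^2$. Replace it by $F\times T_0$, where $T_0$ is a torus with one boundary component, and call the result $X$.

Since $\chi(T_0)-\chi(D^2)$ is even, the degree one map $T_0\to D^2$ preserves stable tangent bundles relative to the boundary. So the induced degree one map $X\to X_0$ preserves $w_2$. Therefore $w_2(X)$ is the pull-back of the generator of $H^2(T^2;\Z/2)$ under the collapse $X\to T_0/\partial T_0=T^2$.

Put $\Gamma=G_0\times\Z^2$ and use the map $X\to BG_0\times T^2$. Let $\rho$ kill $G_0$ and send the generators of $\Z^2$ to $h_1,h_2$. With origin at $o$, this representation is the sum of the four characters of $(\Z/2)^2$. The associated flat bundle on $T^2$ has total Stiefel--Whitney class $(1+\alpha)(1+\beta)(1+\alpha+\beta)=1+\alpha\beta$. So its pull-back $E$ to $X$ has $w_2(E)=w_2(X)$.

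Oriented rank four bundles on a $3$-complex are classified by $w_2$. Hence $E$ is isomorphic to the tangent bundle on $X\setminus\{x_0\}$. We now use the theorem of Gromov and Phillips \cite{Gr,Ph}: a bundle epimorphism from the tangent bundle of an open manifold to the normal bundle of a foliation is homotopic to one induced by a map transverse to the foliation. It gives a map $X\setminus\{x_0\}\to E$, homotopic to the zero section and transverse to the horizontal foliation. Lift it to $\widetilde X\times\R^4$ and project to $\R^4$.
\end{proof}

Choose concentric open balls $U'\subset U$ around $x_0$, and pull back the Euclidean metric. After a large dilation of $\R^4$ centred at $o$, every point of $X\setminus U'$ is the centre of an embedded Euclidean ball of radius $10$, and $U'$ is at distance more than $20$ from $X\setminus U$. Pull back the unit cubes, and let $V$ be the union of those cubes of $\widetilde X$ whose image meets $X\setminus U'$. Each contains a tile. A hole is {\em complete} if all $16$ cubes around its centre lie in $V$.

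Label the odd vertices of $V$ equivariantly with elements of $\Gamma$, so that the label is constant on each lift of $U$. Let $\Delta$ be the simplex with vertex set $\Gamma$. Since $\Gamma$ is torsion-free it acts freely on $\Delta$, and $\Delta/\Gamma$ is a model of $B\Gamma$ with one vertex. A labelled cross-polytope maps canonically to $\Delta$: send its centre to the average of the labels and extend affinely on the cone over each facet. The maps on tiles and complete holes, extended by a constant near $x_0$, give the classifying map $X\to B\Gamma$.

\subsection{Gluing of the holes}
We want to discard the holes and glue their boundaries to each other, respecting labels and indices. This becomes possible after adding some auxiliary pieces.

A {\em pattern} is an oriented cross-polytope whose four axes carry the four indices and whose vertices are labelled in $\Gamma$. Patterns are taken up to isometries preserving these data. The group $\Gamma$ acts on them by multiplying the labels and permuting the indices through $\rho$. Every hole has a pattern. A pattern is {\em elementary} if at least seven of its labels coincide.

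An {\em auxiliary torus} is a copy of the tessellated torus $\R^4/(8\Z)^4$, with either orientation and with arbitrary labels on its odd vertices. Let $\mathcal A$ be the abelian group generated by the patterns, with the following relations:
\begin{enumerate}
\item patterns in the same $\Gamma$-orbit are equal;
\item reversing the orientation changes the sign;
\item elementary patterns are zero;
\item the holes of an auxiliary torus add up to zero.
\end{enumerate}

\begin{lem}\label{cancel}
The complete holes of $V/\Gamma$ add up to zero in $\mathcal A$.
\end{lem}
\begin{proof}
Let $P_c^{ij}(a,b)$ be the pattern with one vertex of index $i$ labelled $a$, one vertex of index $j$ labelled $b$, and the other six labelled $c$. Reflecting one of the remaining axes shows that $2P_c^{ij}(a,b)=0$.

Place a pattern $\pi$ on the hole at the origin of an auxiliary torus, and label all other vertices $c$. Each of the $24$ edges of this hole lies in exactly one other hole, which has no further vertex in common with it. All remaining holes are elementary. Hence
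\begin{equation}\label{edges}
\pi=\sum_{\text{edges of }\pi}P_c^{ij}(a,b),
\end{equation}
where $i,j$ and $a,b$ are the indices and labels of the ends of the edge. Apply this to $\pi=P^{ij}_d(a,b)$. The edges meeting the other two axes cancel in pairs, and we get
\begin{equation}\label{base}
P^{ij}_d(a,b)=P^{ij}_c(a,b)+P^{ij}_c(a,d)+P^{ij}_c(d,b)+P^{ij}_c(d,d).
\end{equation}

For a labelled square $Q$ whose vertices have alternately index $i$ and $j$, let $\omega(Q)$ be the sum of $P_c^{ij}$ over its four sides. By \eqref{base} this does not depend on $c$, so $\omega$ is $\Gamma$-invariant. It vanishes when the labels are constant. Its sum over the six faces of a $3$-cube vanishes, since each edge occurs twice. A hole contains six such squares, its {\em equators}, one for each pair of indices. By \eqref{edges}, we must show that $\omega$ sums to zero over all equators of complete holes of $V/\Gamma$.

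In $\R^4$, the points of index $1$ or $2$ form a cubic lattice $e_1+\Z f_1+\dots+\Z f_4$, where
\[ f_1=e_1+e_2,\quad f_2=e_1-e_2,\quad f_3=e_3+e_4,\quad f_4=e_3-e_4. \]
The equators with these indices are exactly its squares parallel to $f_1,f_2$ or to $f_3,f_4$. Moreover $o=e_1+\frac12(f_3-f_2)$.

Select those $3$-cubes of this lattice that have two opposite faces which are equators, and whose centre differs from $o$, in the direction joining these faces, by an even multiple of the edge length. They are the cubes parallel to $f_1,f_2,f_3$ in alternate layers along $f_3$, and the cubes parallel to $f_2,f_3,f_4$ in alternate layers along $f_2$. Every equator lies in exactly one selected cube. Every other square lies in an even number of them.

Permuting the coordinates gives the same picture for each pair of indices. The rule of selection is invariant under $h_1$ and $h_2$, so it pulls back to $\widetilde X$. Sum $\omega$ over the faces of the selected cubes with non-constant labels, taking one cube from each $\Gamma$-orbit. These cubes lie well inside $V$. The total is zero, and it equals the sum over the equators.
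\end{proof}

\begin{proof}[Proof of Proposition \ref{cycle}]
By Lemma \ref{cancel}, we can add to $V$ finitely many free $\Gamma$-orbits of auxiliary tori so that the non-elementary holes are matched equivariantly in pairs with opposite patterns. Keep only the tiles, with their gluings along blue facets. Glue the boundaries of matched holes by orientation-reversing isometries that preserve labels and indices. Glue the boundary of each complete elementary hole to itself, equivariantly, by reversing three axes on which the label is constant. This involution reverses the orientation and moves every triangle and every facet.

Around each triangle of a complete hole there are now four tiles. The return map preserves indices, so it is the identity. Divide by $\Gamma$. No cycle of tiles is shortened, because $\Gamma$ is torsion-free. No edge is reversed either. Indeed, an element of $\Gamma$ reversing an edge would exchange its two labels and so be trivial, whereas the gluings preserve the two distinct indices of its ends.

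We have obtained a finite oriented complex $K_0$ with a map to $B\Gamma$. Its unpaired facets lie over $U$ and are sent to the base point. We compute its class relative to the $1$-skeleton of $B\Gamma$. The tiles and holes of $V/\Gamma$ together represent $[X]$. Those of an auxiliary torus represent zero, because the torus lifts to $\Delta$. Matched holes cancel, and elementary holes map into the $1$-skeleton. Thus $K_0$ represents the image of $[X]$. The tiles of $V/\Gamma$ are connected through facets. By the same computation the components of $K_0$ that do not contain them represent zero, and we discard these.

Finally take the double mirroring of $K_0$ along its unpaired facets, and let $K$ be the component containing the first sheet. A triangle on the boundary of $K_0$ lies either in a single tile with both facets unpaired, or in two tiles with both red facets unpaired. So $K$ is admissible. Let $f$ be the map $K_0\to B\Gamma\to BG$ on the first sheet and the {\em constant} map on the other sheets. Then $f_*[K]=z$.
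\end{proof}

\section{Some pieces made of blocks}\label{pieces}

We now build pieces that let us lead cusps along prescribed paths without adding fundamental group. Each piece has one or two {\em entries}, which are ports used to attach it. Its other unglued ports are {\em free}. A chain of strands with both ends on free ports is an {\em arc}. We will eventually double along all free ports, so that every arc becomes a toric cusp. We also mark some meridians, which will be used as slopes.

We need some notation for a block with entry $e_1$. For $\sigma\in\{\pm\}^3$, let $F^\pm_\sigma$ be the facet with signs $(\pm,\sigma)$. One of these two facets is red and the other is blue, and only $F_\sigma^+$ meets the entry. View the $\sigma$ as the vertices of a cube. Its twelve edges $\sigma\sigma'$ correspond to the twelve strands that avoid the ports $\pm e_1$. One coloured meridian of such a strand ties $F^+_\sigma$ to $F^-_{\sigma'}$, and the other ties $F^+_{\sigma'}$ to $F^-_\sigma$.

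\begin{enumerate}
\item A {\em red leaf} is a block with entry $e_1$ and seven free ports. We mark the red meridians of the seven strands along a Hamiltonian path of the cube, and the blue meridians of the other five of these twelve strands. A {\em blue leaf} is defined by exchanging the colours.
\item A {\em plug} is a block with entry $e_1$, with red leaves attached at $\pm e_2,e_4$ and blue leaves attached at the other four ports.
\item A {\em bent reflector} is a block with entry $e_1$, whose ports $e_2$ and $e_3$ are glued by the reflection exchanging them. Plugs are attached at the other five ports. The strands $e_1e_2$ and $e_3e_1$ form a chain joining two adjacent cusps of the entry, which we call its {\em wire}. The strand $e_2e_3$ closes up with trivial monodromy to a {\em short cusp}.
\item A {\em straight reflector} is a block with entry $e_1$ whose wire visits the ports
\[ e_1,\ -e_2,\ e_3,\ e_4,\ e_2,\ e_1. \]
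At each of the four intermediate ports, the incoming and outgoing strands end on adjacent cusps, and we join them by a bent reflector. The other three ports get plugs. The wire joins two opposite cusps of the entry.
\item A {\em connector} is a block with two entries $\pm e_1$. At each of $e_2,e_3,e_4$ we attach a straight reflector joining the cusps $\pm e_1$. The other three ports get plugs. The connector has three wires, which run from the vertices of a red face of one entry to the vertices of a blue face of the other.
\end{enumerate}

The dual graph of each piece is a tree with one loop added for each bent reflector. A longitude of the short cusp runs once along this loop.

\begin{lem}\label{gadget}
Let $\mathcal P$ be a plug, a reflector or a connector.
\begin{enumerate}
\item If the marked meridians are null-homotopic in a space containing $\mathcal P$, then every block of $\mathcal P$ is null.
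\item Every chain of strands in $\mathcal P$, other than the wires and the short cusps, has an end on a free port.
\item Any two free ports of $\mathcal P$ are joined by a sequence of unmarked arcs of $\mathcal P$.
\end{enumerate}
\end{lem}
\begin{proof}
In a red leaf, the Hamiltonian path ties all red facets. Every vertex of the cube lies on an edge outside the path, so every blue facet is tied to one that meets the entry. The analogous statements hold for a blue leaf. By Lemma \ref{null}, the central block of a plug is null, and then so are its leaves. In each later piece, the central block has earlier pieces attached at two opposite ports and at a third one, so it is null too.

In a leaf every strand has an end on a free port, and the six unmarked strands at $-e_1$ join all the free ports. We prove (2) and (3) by going down the list. A strand of the central block that is not part of a wire or a short cusp enters an attached piece away from its wire, and so leads to a free port. Such strands also join the attached pieces into a connected graph. For a straight reflector, the strands at $-e_1$ already do so. In the other cases, all strands between attached pieces are available.
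\end{proof}

\begin{oss}\label{sign}
Suppose that a closed chain runs along a wire of a connector. By Lemma \ref{twist}, we can reglue the straight reflector on that wire so as to change the sign of the monodromy of this chain. The other wires and the short cusps are unaffected, and Lemma \ref{gadget} remains valid.
\end{oss}

\section{A Dehn filling with prescribed fundamental group}\label{group}

Fix an admissible complex $K$, with its hyperbolic manifold $N$ and boundary $Y$. We first build a manifold $\Lambda$ that relates the paths in $N$ to strands between ports.

For each tile $t$ of $K$ and each of its eight vertices $u$, take a copy $L(t,u)$ of $\mathcal C$. Call its red and blue facets {\em near} if they meet the green facet $u$, and {\em far} otherwise. Call the green facet $u$ its {\em bottom}, the facet $-u$ its {\em top}, and the other six green facets its {\em sides}. Glue the near facets as they are glued in $K$, and take the double mirroring along the far facets. The bottoms form one copy of $Y$ in each sheet. Each top meets only far facets, so it gives a port.

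The sides form two boundary components for each edge $e=uw$ of $K$. One is made of the sides $w$ of the cells $L(t,u)$, the other of the sides $u$ of the cells $L(t,w)$. Choose a translation $\tau_e$ of the torus $T_e$ as follows:
\begin{enumerate}
\item if $e$ has type $AB$, it is the identity;
\item if $e$ has type $AA$, it moves each square one step across a red side;
\item if $e$ has type $BB$, it moves each square one step across a blue side.
\end{enumerate}
Suppose that $\tau_e$ sends a square in the tile $t$ to a square in the tile $t'$. There is a unique isometry $t\to t'$ that exchanges the ends of $e$ and induces $\tau_e$ on this square. Use it, in each sheet, to glue the side $w$ of $L(t,u)$ to the side $u$ of $L(t',w)$. These maps preserve colours and the distinction between near and far, and they fit together to an isometry of the two boundary components. They reverse the orientations given by $K$. The result $\Lambda$ is therefore an oriented hyperbolic manifold, and each of its four copies of $Y$ is oriented as $\partial N$ up to a global sign.

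\begin{lem}\label{layer}
The cusps of $\Lambda$ are of three kinds:
\begin{enumerate}
\item for each sheet and each edge $e$, a product $T_e\times I$ joining the two corresponding cusps of $Y$ through the translation $\tau_e$;
\item strands, each joining a cusp of the top of $L(t,u)$ to a cusp of the top of $L(t',w)$ across a glued side;
\item toric cusps.
\end{enumerate}
\end{lem}
\begin{proof}
The ideal vertices of $L(t,u)$ on the bottom give the first kind. Those on the top meet no near facet, and give the second kind. Every other ideal vertex corresponds to an edge $wx$ such that $uwx$ is a triangle. The four cells around this triangle, in the four sheets, give a product of a $4\times4$ torus with an interval. These products are concatenated into closed chains by the gluings of the sides.

Each triangle has exactly one edge $e$ of type $AA$ or $BB$, and it corresponds to a vertex of the tiling of $T_e$. At an edge of type $AB$, the chain keeps the same triangle and the same four tiles. At $e$, it moves to another triangle containing $e$ by a translation of $T_e$. The sheets are always preserved. A parallel co-orientation of the red lines of $T_e$ thus orients one direction of the fibre consistently along the chain. Since $\Lambda$ is oriented, the monodromy is a translation.
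\end{proof}

Give $BG$ a cell structure with one vertex $*$, and identify $H_4(G)$ with $H_4(BG,BG^{(2)})$. From now on cusps are truncated whenever we speak of maps or fillings.

\begin{prop}\label{half}
Let $G$ be finitely presented and let $f:K\to BG$ be cellular. There is a connected oriented hyperbolic manifold $D$, tessellated by copies of $\mathcal C$, with geodesic boundary $Y$ and the following properties.
\begin{enumerate}
\item Its cusps are toric, except for one product cusp for each edge $e$, as in Lemma \ref{layer}(1).
\item There are a filling $\overline D$ of the toric cusps and a map $\Phi:(\overline D,Y)\to(BG,*)$ inducing an isomorphism of fundamental groups. The map $\Phi$ runs along $f(e)$ on the product cusp of $e$, and it represents $\pm f_*[K]$.
\item The map $\Phi$ is constant on one toric cusp, and it still induces an isomorphism if this {\em spare} cusp is left unfilled.
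\end{enumerate}
\end{prop}

\begin{proof}
{\em The diagram.} Choose a closed connected oriented surface $S$ and a map $S\to BG$ that is onto on fundamental groups. For each top port of $\Lambda$, choose a point of $S$ mapping to $*$. Attach a block to that port along its port $e_1$, and put a plug at $-e_1$. The six strands of $\Lambda$ arriving at the top port continue to the ports
\[ e_2,\ e_3,\ e_4,\ -e_2,\ -e_3,\ -e_4 \]
of the new block, and we order them cyclically in this way.

For each strand of $\Lambda$, draw a path in $S$ between the points corresponding to its ends, respecting these cyclic orders. If the strand crosses from $L(t,u)$ to $L(t',w)$, choose the path to represent the same element of $G$ as the edge $uw$. Draw also finitely many closed curves that normally generate the kernel of $\pi_1(S)\to G$. Finally draw enough contractible closed curves that, in general position, the union of all paths and curves is a connected graph $\mathcal D$ whose complementary faces are discs. We include a small circle on which the map to $BG$ is constant, and we homotope the map so that it sends $\mathcal D$ into $BG^{(1)}$.

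{\em The manifold.} Each six-valent vertex of $\mathcal D$ already has a block. Its six half-edges correspond to the six ports listed above, and its six corners to the strands between consecutive ports. For each crossing of $\mathcal D$ take a block, assign the ports $e_1,\dots,e_4$ cyclically to the half-edges, and plug the other four ports. The strands $e_1e_3$ and $e_2e_4$ correspond to the two branches. The other four strands among these ports correspond to the corners.

At the port of a half-edge we now have three distinguished cusps, one for the path or curve and one for each adjacent corner. They are the vertices of a face of the octahedron. For each edge of $\mathcal D$, join its two ports by one connector if these faces have different colours, and by two connectors in series otherwise. Choose the gluings so that the three wires match the distinguished cusps as in the diagram. Let $\mathcal H$ be the union of all the blocks used so far.

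In $\Lambda\cup\mathcal H$ there is a closed chain for each face of $\mathcal D$, for each closed curve, and for each path together with its strand in $\Lambda$. By Remark \ref{sign} we can make all these cusps toric. By Lemma \ref{gadget}(2), the other chains meeting $\mathcal H$ are short cusps and arcs.

Double $\Lambda\cup\mathcal H$ along the free ports, and write $\mathcal H'$ for the second copy of $\mathcal H$. The boundary of the double consists of eight copies of $Y$, four with each orientation. Attach copies of $N$ to seven of them, and call the result $D$. In these seven sheets, the product cusps close up to mapping tori of the translations $\tau_e$. This proves (1).

{\em The slopes.} We use the same slopes on both halves of the double.
\begin{enumerate}
\item[(i)] On a marked arc take the marked meridian. On any other arc take the longitude obtained by doubling a segment along the arc.
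\item[(ii)] On the short cusps, and on the cusps of the faces, curves and paths, take longitudes.
\item[(iii)] On the cusps of Lemma \ref{layer}(3) take meridians.
\item[(iv)] On the mapping torus of $\tau_e$ take the following longitude. Start in $L(t,u)$ and cross the side into $L(t',w)$. If $\tau_e$ is a step across a red or blue side, cross the corresponding near facet back to $L(t,w)$. Then return to $L(t,u)$ through the cell $t$ of $N$. The loops obtained from the different squares of $T_e$ are parallel.
\end{enumerate}

{\em The map.} On the copies of $N$, let $\Phi$ be the composition $N\to K\to BG$. On the two copies of $\Lambda$, let it be constant except on a collar of the glued sides, where it runs along $f(e)$. On $\mathcal H$ and $\mathcal H'$, collapse onto $\mathcal D$ and map to $BG$. Outside the copies of $N$ the image lies in $BG^{(1)}$.

On each toric cusp, $\Phi$ factors through the base circle of the mapping torus. It therefore extends into $BG^{(1)}$ over the fillings along meridians. By construction, each longitude in (i), (ii) and (iv) is trivial in $G$, so $\Phi$ extends into $BG^{(2)}$ over those fillings. Only the seven copies of $N$ contribute to the class of $\Phi$. Four have one sign and three the other, so the class is $\pm f_*[K]$.

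{\em Loops in $\mathcal H\cup\mathcal H'$.} By Lemmas \ref{gadget}(1) and \ref{null}, every block of $\mathcal H\cup\mathcal H'$ is null in $\overline D$. The class of a loop thus depends only on its image in the dual graph. This graph consists of two copies of the dual graph of $\mathcal H$, joined by an edge $s_y$ for each free port $y$. The short cusps kill the loops of the bent reflectors.

Call a {\em unit} either a connector, or the block of a vertex of $\mathcal D$ with its plugs. Contracting each unit turns the dual graph of $\mathcal H$ into a subdivision of $\mathcal D$. An unmarked arc from $y$ to $y'$ along a path $\delta$ imposes the relation $s_y\delta'=\delta s_{y'}$, where $\delta'$ is the mirror copy of $\delta$. By Lemma \ref{gadget}(3), all the edges $s_y$ of one unit become equal.

Each gluing between two units is crossed once by an unmarked arc contained in these two units. For the block of a vertex of $\mathcal D$, take a strand from the glued port to a plug. For two connectors, take any cusp of the glued port that is not on a wire. So every edge of the second copy of $\mathcal D$ is expressed in terms of the first, and the image of $\pi_1(\mathcal H\cup\mathcal H')$ is generated by $\pi_1(\mathcal D)$. The longitudes of the faces and of the normal generators show that this image is a quotient of $G$. The composition of this quotient map with $\Phi_*$ is the identity of $G$.

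{\em All other loops.} It remains to show that $\pi_1(\mathcal H\cup\mathcal H')\to\pi_1(\overline D)$ is onto. Each cell $L(t,u)$, in each of the eight sheets, touches exactly one top port, and this port is null. A path between two such cells therefore determines a homotopy class of paths between base points on their ports. Call the path {\em reducible} if this class has a representative in $\mathcal H\cup\mathcal H'$. A path crossing a facet inside $N$ can be pushed across $Y$, so it is enough to show that the following paths are reducible.
\begin{enumerate}
\item[(a)] Crossing a far facet. This can be done inside the top port.
\item[(b)] Crossing a side. The path runs along a strand of $\Lambda$. The cusp containing this strand has null fibre and is filled along a longitude, which returns through $\mathcal H$ or $\mathcal H'$.
\item[(c)] Passing from $L(t,u)$ to $L(t,w)$ through the cell $t$ of a copy of $N$. If $uw$ has type $AB$, this follows from (iv) and (b). The edges of type $AB$ connect all eight vertices of $t$, and the cell is simply connected, so the general case follows.
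\item[(d)] Crossing a near facet, in a sheet with a copy of $N$. Every red tetrahedron of $K$ has an edge $e$ of type $AA$, and $\tau_e$ moves some square across it. By (iv), (b) and (c), the crossing of this facet at one end of $e$ is reducible. By (c), so are the crossings at its other three vertices. For a blue tetrahedron use its edge of type $BB$.
\item[(e)] Crossing a near facet in the eighth sheet. Each near facet meets a far facet along a ridge. Sliding over this ridge and using (a), we move the crossing into another sheet, where (d) applies.
\end{enumerate}
This proves (2). We never used the relations imposed by the contractible curves. A cusp of the small circle is therefore spare, which proves (3).
\end{proof}

\subsection{Gluing of the boundary components}

\begin{proof}[Proof of Theorem \ref{realize}]
Take $K$ and $f$ from Proposition \ref{cycle}. Make $f$ cellular and constant on a maximal tree of the $1$-skeleton of $K$. Apply Proposition \ref{half} twice with the same $\Lambda$: to $(G,f)$, obtaining $D$, and to the trivial group, obtaining $D_1$. Let $M$ be the result of gluing $D$ to $D_1$ by the identity of $Y$. It is orientable. The product cusps are doubled, so all cusps of $M$ are toric.

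The components of $Y$ are null in $\overline D$, and $\overline D_1$ is simply connected. Hence $\pi_1(\overline D\cup\overline D_1)$ is the free product of $G$ with a free group having one generator for each edge of the maximal tree. These generators are longitudes of the corresponding doubled cusps. Fill those cusps along them, and fill the other doubled cusps along meridians. The result $\overline M$ has fundamental group $G$.

The map equal to $\Phi$ on $\overline D$ and constant on $\overline D_1$ extends into $BG^{(1)}$ over the new fillings, and it induces this isomorphism. For one orientation of $\overline M$ it sends the fundamental class to $z$.

All of this holds for every slope on the spare cusp of $D$. Let $M^\circ$ be the manifold with that cusp unfilled. Its universal cover is contained in that of $\overline M$, so we are done if it is not spin. Otherwise it has a unique spin structure. On one lift of the boundary $T^3$, this structure differs from the translation-invariant one by a class in $H^1(T^3;\Z/2)$. Choose a slope on which this class vanishes. The induced structure on the slope is the non-bounding one, so it does not extend over the filling. The universal cover of $\overline M$ is then not spin.
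\end{proof}

\section{Connected sums}\label{stab}

\begin{prop}\label{sum}
Let $\overline M$ be a Dehn filling of an oriented hyperbolic manifold $M$. Suppose that $M$ contains a port $\Sigma$ which is null in $\overline M$. Then another such filling, again containing a null port, is diffeomorphic to the connected sum of $\overline M$ with four $S^2$-bundles over $S^2$.
\end{prop}
\begin{proof}
Cut $M$ along $\Sigma$ and insert the double of a block along its seven ports other than $e_1$. The cusps crossing $\Sigma$ are only lengthened, and we keep their slopes. There are $18$ new toric cusps. In the notation of section \ref{pieces}, choose an oriented Hamiltonian cycle of the cube. For each of its eight edges $\sigma\to\sigma'$, fill along the meridian that ties $F^+_\sigma$ to $F^-_{\sigma'}$. Fill the other ten cusps along the doubled segments.

Let $Q$ be the truncated block with a copy of $(S^1\times D^2)\times I$ attached along each of these eight strands, killing the chosen meridian. The piece inserted into $\overline M$ is the double of $Q$ along the part of its boundary away from $\Sigma$. The new filling is therefore the upper boundary of the $5$-manifold obtained by attaching $Q\times[-1,1]$ to $\overline M\times[0,1]$ along a neighbourhood $\Sigma\times[-1,1]$ of the truncated port.

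We describe $Q$ by handles relative to $\Sigma$. Cutting the block along the facets $F^-_\sigma$ leaves a collar of $\Sigma$, since the facets $F^+_\sigma$ are orthogonal to $\Sigma$. Each $F^-_\sigma$ has two copies in the block, and these are the cocores of sixteen $1$-handles. The eight ridges $F^+_\sigma\cap F^-_\sigma$ and the twelve ridges $F^-_\sigma\cap F^-_{\sigma'}$ are cocores of $2$-handles. The filling at $\sigma\to\sigma'$ adds a $2$-handle along the meridian and a $3$-handle. This $3$-handle runs exactly once over the handle of $F^-_\sigma\cap F^-_{\sigma'}$, which no other $3$-handle meets. We cancel these eight pairs.

Hence the $5$-manifold is $\overline M\times[0,1]$ with sixteen $1$-handles and twenty $2$-handles. The meridian at $\sigma\to\sigma'$ runs once over one of the two $1$-handles of $F^-_{\sigma'}$, and over no other $1$-handle. The handle of $F^+_{\sigma'}\cap F^-_{\sigma'}$ runs once over each of these two, and over no other. So all $1$-handles cancel.

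Four $2$-handles remain, attached along circles homotopic into $\Sigma$. These circles are null-homotopic in $\overline M$, so they bound disjoint discs. Surgery on each of them adds an $S^2$-bundle over $S^2$ as a connected summand. The two copies of $\Sigma$ are still null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the stable classification of Kreck \cite[Theorem C]{Kr}. Consider two closed connected oriented smooth $4$-manifolds with non-spin universal covers and equal signatures. Suppose that some isomorphism of their fundamental groups matches the images of their fundamental classes. Then they become diffeomorphic after connected sums with suitable numbers of copies of $S^2\times S^2$. Recall also that, for a manifold with non-spin universal cover, connected sums with the two bundles $S^2\times S^2$ and $\CP\#\CPb$ give diffeomorphic results.

If $X$ has signature zero and non-spin universal cover, put $X_1=X$. Otherwise, obtain a manifold $X_1$ with these properties by adding copies of $\CP$ and $\CPb$. Apply Theorem \ref{realize} to $G=\pi_1(X_1)$ and to the image $z$ of $[X_1]$. The filling $\overline M$ has signature zero, so for some $r$ and $s$
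\[ \overline M\#r(S^2\times S^2)\cong X_1\#s(S^2\times S^2). \]
The manifold $M$ contains null ports. By Proposition \ref{sum}, the manifold $\overline M\#4j(S^2\times S^2)$ is a Dehn filling of a hyperbolic manifold for every $j\geq0$. For $4j\geq r$ and $k=s+4j-r$, it is diffeomorphic to
\[ X_1\#k(S^2\times S^2)\cong X_1\#k\CP\#k\CPb. \qedhere \]
\end{proof}

\begin{oss}
All the hyperbolic manifolds above are tessellated by regular ideal $24$-cells. The link complements of Theorem \ref{main} therefore lie in a single commensurability class, that of the small manifolds of \cite{RT}, \cite{KM} and \cite{Sl}.
\end{oss}

\end{document}
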